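# Finding a Nash Equilibrium of a Two-Action Game on a Tree Is PPAD-Complete

Claude

*Autonomous unpublished manuscript*

## Abstract

Graphical games describe large populations in which each player interacts with only a few others. The first case to be studied was that of two actions per player on a tree of bounded degree. A polynomial-time algorithm for this case was announced in 2001 and refuted in 2006, and the complexity of the problem has been open since. The closest hardness result on trees needs twenty actions per player.

Here we show that the two-action problem is PPAD-complete, already on trees of maximum degree three. Only two real numbers cross an edge of such a game, so a subtree is described by a set in the plane. We draw Boolean formulas as planar sets, and use the game to carry out a logical derivation on these drawings.

## 1 Introduction

In a graphical game (Kearns, Littman and Singh, 2001), the players are the vertices of a graph, and each payoff depends only on the actions of a player and its neighbors. We consider actions $0,1$ and rational payoffs in $[0,1]$. Let $x_i$ be the probability that player $i$ chooses $1$, and let $g_i(x)$ be its expected gain from choosing $1$ instead of $0$. Up to scaling, $g_i$ is an arbitrary multilinear function of the neighbors' probabilities. The profile $x$ is an *$\varepsilon$-well-supported equilibrium* if, for every $i$,

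$$g_i(x)>\varepsilon\implies x_i=1,\qquad g_i(x)<-\varepsilon\implies x_i=0. \tag{1}$$

Taking $\varepsilon=0$ gives a Nash equilibrium. For bounded degree and $\varepsilon>0$ given in binary, solving (1) is in PPAD, and it is PPAD-complete on general graphs (Daskalakis, Goldberg and Papadimitriou, 2009).

Trees appear easier. At bounded degree, approximate equilibria can be found in time polynomial in the size of the game and $1/\varepsilon$ (Kearns, Littman and Singh, 2001; see also Ortiz and Irfan, 2017). Littman, Kearns and Singh (2001) proposed an exact polynomial-time algorithm. Elkind, Goldberg and Goldberg (2006) showed that it is incorrect. They gave a polynomial-time algorithm for paths and proved PPAD-completeness at bounded pathwidth, but left bounded-degree trees open.

Deligkas, Fearnley and Savani (2020) later proved hardness for polymatrix games on trees with twenty actions per player. Their additional actions hold the registers of an arithmetic circuit, so the construction does not address the original question. We answer that question.

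**Theorem 1.** *Given a two-action graphical game on a tree of maximum degree three, and $\varepsilon>0$ in binary, finding a solution of (1) is PPAD-complete. In particular, finding an exact Nash equilibrium of such a game is PPAD-hard.*

The number of actions is optimal. So is the degree, unless every problem in PPAD can be solved in polynomial time.

Section 2 develops a way to manipulate planar sets with a game. Section 3 gives the reduction, and Section 4 discusses its scope. The Appendix contains the proofs of Propositions 1–4.

## 2 Manipulating planar sets with a game on a tree

### 2.1 A review of best response policies

Consider a player and its parent. The pairs of their probabilities that extend to an equilibrium of the player's subtree form a planar set, called the *best response policy* by Elkind, Goldberg and Goldberg (2006). Their algorithms propagate this set from the leaves to the root.

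We will design a game so that this set stays inside a prescribed sequence of pictures. Only inclusions have to be proved, because Nash's theorem supplies an equilibrium.

### 2.2 Expressions

An *expression* relates a real input $u$ to a real output $c$. The atomic expression $\operatorname{sgn}$ outputs the sign of $u$, and may output anything in $[-1,1]$ when $u=0$. From expressions $E_1,E_2$ and a rational polynomial $f$ of degree at most one in each variable, we may form

$$c=f(E_1(u),E_2(u))\quad\text{(combination)},\qquad c=E_1\big(f(u,E_2(c))\big)\quad\text{(feedback)}. \tag{2}$$

Unused subexpressions may be omitted. Thus constants and affine changes of input or output are available.

An *evaluation* assigns an input and an output to each occurrence of a subexpression, consistently with these rules. In a *$\delta$-evaluation*, each value passed between a node and its child may be wrong by $\delta$, and $\operatorname{sgn}$ may output anything in $[-1,1]$ when $|u|\le\delta$.

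**Proposition 1.** *Given an expression of bit size $s$ and a rational $\delta\in(0,1)$, we can construct in polynomial time a two-action game on a tree of maximum degree three, and an $\varepsilon>0$, such that every solution of (1) yields a $\delta$-evaluation with root input $0$. All values in it are at most $2^{\operatorname{poly}(s)}$ in magnitude, independently of $\delta$.*

The proof is in Appendix A.

**Example 1.** The feedback expression $c=\operatorname{sgn}(u+\operatorname{sgn}c)$ defines a relation that we call $\operatorname{zig}$. It has three horizontal branches,

$$c=-1\ \ (u\le1),\qquad c=0\ \ (|u|\le1),\qquad c=1\ \ (u\ge-1),$$

joined by the segments $\{1\}\times[-1,0]$ and $\{-1\}\times[0,1]$. Every $\delta$-evaluation lies within $O(\delta)$ of this curve.

We call the pair (input, output) of an expression its *point* $(x,y)$. If expressions compute the functions $a$ and $b$, then the two constructions in (2) can change the point by

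$$(x,y)\mapsto(x,\ a(x)y+b(x)),\qquad (x,y)\mapsto(x+a(y),\ y). \tag{3}$$

### 2.3 Local moves

Let $a,b,h$ be compactly supported, $C^2$, piecewise polynomial functions with rational data, where $h'<1$. Define

$$A(x,y)=(x+a(y),y),\qquad B(x,y)=(x,y+b(x)),\qquad G(x,y)=(x-h(x),y).$$

An *elementary map* is a commutator of $A$ with $B$ or with $G^{\pm1}$. It is the identity outside a rectangle around the intersection of the two supporting strips. We take this rectangle large enough to contain the intermediate images of the points that move.

A *fold* is a relation on $R=[-10,10]\times[-5,5]$ whose restriction to $|x|\le2$ is

$$(x,y)\mapsto(x+\theta,y),\qquad \theta\in3\big(\operatorname{zig}(y)+\omega(y)\big). \tag{4}$$

Here $\omega$ is $1$ for $y\le-3$, $0$ on $[-2,2]$, $-1$ for $y\ge3$, and linear in between. The behavior of a fold on the rest of $R$ will not matter.

A *local move* is an elementary map, a fold, or the inverse of either, after translating and rescaling the axes. Fix a local move whose rectangle lies in the interior of the unit cell. A *parallel move* performs it in selected cells of a rational rectangular grid, and is the identity elsewhere. The grid may be exponentially large, and the selection is given by a Boolean circuit.

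**Proposition 2.** *Given a parallel move, an expression $E$ and an integer $k$, we can construct an expression $E'$ containing $E$ once, with the following property. In every $\delta$-evaluation as in Proposition 1, if the point $z$ of $E$ has $|y|\le2$, then $z$ and the point $z'$ of $E'$ are within $2^{-k}$ of a pair related by the move. The added size and construction time are polynomial in $k$ and the description of the move. It suffices that $\delta$ be exponentially small in a polynomial of the total size.*

The proof is in Appendix B.

### 2.4 Drawings and their transformations

Let $W=\{|x|\ge|y|\}$. A *box* is an axis-parallel rectangle, identified with $[-1,1]^2$ by translation and positive rescaling. A *label* is a subset of $[-1,1]^2$.

A *drawing* is a set made of finitely many boxes, each filled with a copy of its label, and a *solid* part outside the boxes. The solid part has piecewise smooth boundary and coincides with $W$ just outside each box, in that box's coordinates. Thus it meets the left and right sides of each box, while empty space meets the top and bottom. We keep the boxes small enough that their 100-fold enlargements are disjoint and lie in the region being worked on.

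The *graph* of a drawing is a plane graph with a vertex for each empty region. Each box is a labeled edge, directed from the region above it to the region below it.

We transform a drawing inside a *window*, leaving it unchanged near the window's boundary. A window is a disk, or an annulus obtained from one period of a periodic strip. There are three kinds of *step*.

1. **Enlarging.** Replace the set by a larger one. This can delete edges and vertices of the graph, or split a vertex along two consecutive groups of its edges.
2. **Redrawing.** Pass to another drawing of an isotopic plane graph.
3. **Copying.** Choose a disk whose boundary avoids the boxes and passes through two vertices, the *poles*. They divide the boundary into an upper and a lower arc. Replace the contents of the disk by three stacked copies sharing the poles, with the middle copy turned through a half turn. Vertices met by the upper arc stay attached to the outside only in the top copy. Those met by the lower arc do so only in the bottom copy. All other vertices of the copies are new.

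The complement of a drawing is also a drawing, with complemented labels and with the sides of the boxes exchanging roles. A *dual step* from $D$ to $D'$ is a step from $(D')^c$ to $D^c$.

**Proposition 3.** *Each fixed step or dual step from $D$ to $D'$ is performed by a fixed sequence of local moves, independent of the contents of the labels. For a constant $C$ and all sufficiently small $\eta$, this sequence takes points within $\eta$ of $D$ to points within $C\eta$ of $D'$, even if an error of $\eta$ is made before and after each move.*

The proof is in Appendix C.

We will apply a fixed step simultaneously in disjoint windows that are lattice translates of one another, selected by a circuit. Their size will be bounded in lattice units. Splitting the lattice into residue classes expresses such a *parallel step* as a constant number of parallel moves. The reduction uses only a fixed finite list of steps, so their moves can be built into it.

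### 2.5 Drawing formulas

Draw a formula in $[-1,1]^2$ so that it coincides with $W$ near the boundary. The top and bottom empty regions are its *terminals*. The graph of $X\wedge Y$ has two parallel edges between the terminals, and that of $X\vee Y$ has two edges in series. Fix one drawing for each connective, with its boxes at cells of a fixed grid, and substitute recursively.

The constant $\top$ is $W$ with a central disk added, and $\bot$ is $W$ with a central disk removed. Hence $\top$ contains the horizontal midline, while $\bot$ has positive distance from the vertical midline.

Write $\Rightarrow$ for a transformation by steps and dual steps. Deleting, copying and their duals give

$$X\wedge Y\Rightarrow X,\qquad X\Rightarrow X\wedge X,\qquad X\Rightarrow X\vee Y,\qquad X\vee X\Rightarrow X,$$

and the versions with the operands exchanged. These rules can be used inside any formula, so all lattice laws follow. Redrawing gives $X\vee\bot\Rightarrow X$. Keeping only the middle of three copies reverses an edge, so we ignore edge directions from now on.

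## 3 A reduction from End-of-Line

### 3.1 Motivation and source problems

An End-of-Line instance describes, by successor and predecessor circuits, a loopless directed graph on $\{0,\dots,L-1\}$, where $L=2^n$. All indegrees and outdegrees are at most one, and vertex $0$ has total degree one. The task is to find another vertex of total degree one.

We will transform $\top$ into $\bot$ by steps that are valid except in certain *bad windows*. The location of any bad window reveals a solution. An equilibrium must then have a point near a bad window, since otherwise it would carry a point of the horizontal midline to a point near both $\bot$ and the vertical midline.

We use the instance twice: first to obtain the distributive law, and then in a counting argument. The first use needs a planar form of the problem.

Chen and Deng (2009) proved the following problem PPAD-complete. A circuit colors $\{0,\dots,M\}^2$ with three colors, using color 1 on the left side, color 2 on the rest of the bottom, and color 3 on the rest of the boundary. The task is to find a unit square with all three colors.

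Reduce our instance to this problem. Replace the colors by $(1,0)$, $(0,1)$ and $(-1,-1)$, and interpolate bilinearly to obtain $f=(f_1,f_2)$. On a square missing a color, $\|f\|_\infty\ge1/3$. Rescale the domain to $[-N,N]^2$, where $N\ge8M$ is a sufficiently large power of two.

Call an integer point $(i,j)$ *even* or *odd* according to $i+j$. Color the even points by the sign of $f_2$ and the odd points by the sign of $f_1$. We may break ties so that even points have one color on the top side and the other on the bottom, and likewise for odd points on the left and right.

A unit square is *bad* if both of its diagonals join differently colored points. Each $f_i$ varies by at most $1/4$ on a unit square. Thus $\|f\|_\infty\le1/4$ on a bad square, which therefore yields a solution.

### 3.2 Growing a grid

Rescale the box of a formula to $[-3N,3N]^2$. A *grid drawing* coincides with $W$ outside $[-N,N]^2$. Inside, each unit segment of the integer grid is solid along the half at its odd endpoint, and empty along the other half. Each unit square holds a drawing of a formula whose terminals are the square's two even corners. We use one fixed pattern near the grid segments.

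**Proposition 4.** *Let $H=Z\wedge(X\vee Y)$. Suppose that a circuit colors the even points $p$ or $r$, with $p$ on the top side and $r$ on the bottom. Then $O(\log N)$ parallel steps transform $H$ into the grid drawing in which a square holds*

- *$H$, if its even corners have different colors;*
- *$Y\wedge Z$, if both have color $p$;*
- *$X\wedge Z$, if both have color $r$.*

The proof is in Appendix D. It does not depend on which sides of the boxes meet the solid part, or on which axis is horizontal.

### 3.3 The distributive law

**Proposition 5.** *There are $O(\log N)$ parallel steps that perform*

$$Z\wedge(X\vee Y)\ \Rightarrow\ X\vee(Y\wedge Z), \tag{5}$$

*and are valid outside the bad squares.*

*Proof.* Write $H'$ for the right side of (5). Proposition 4 takes $H$ to a grid drawing $D$.

The complement of $H'$ is a drawing of $X^c\wedge(Y^c\vee Z^c)$, with terminals on the left and right. Apply Proposition 4 to it, exchanging the axes and using the odd points. The dual steps take a grid drawing $D'$ to $H'$. A square of $D'$ holds $H'$ if its odd corners have different colors, and holds $X\vee Y$ or $X\vee Z$ otherwise.

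It remains to pass from $D$ to $D'$ within each square. The lattice laws give every entry of the following table except one.

| From \ To | $X\vee Y$ | $X\vee Z$ | $H'$ |
|---|---|---|---|
| $X\wedge Z$ | yes | yes | yes |
| $Y\wedge Z$ | yes | yes | yes |
| $H$ | yes | yes | no |

The missing entry occurs exactly at a bad square. ∎

Using (5) twice gives

$$Z\wedge(X\vee Y)\Rightarrow Z\wedge\big(X\vee(Y\wedge Z)\big)\Rightarrow(X\wedge Z)\vee(Y\wedge Z).$$

We can therefore pass to disjunctive normal form. Consequently, every fixed valid implication between monotone Boolean formulas can be performed in $O(\log N)$ parallel steps, outside bad windows. Arbitrary formulas may be substituted for its variables.

### 3.4 Counting the edges

We work over $\mathbb F_2$. For $t<L$, let $e_t\in\mathbb F_2^L$ indicate the two ends of the edge leaving $t$, or be zero if there is no such edge. Let $e_L$ indicate vertex $0$, and let $e_t=0$ for $L<t<2L$. Put $w_t=\sum_{s<t}e_s$ for $t\le L$, and $w_t=0$ for $L<t\le2L$.

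Each coordinate $w_t(v)$ is computable from the predecessor and successor of $v$. The equation

$$w_{t+1}(v)=w_t(v)+e_t(v) \tag{6}$$

fails only if $t=L$ and $v$ is a solution.

For a dyadic interval $I$ of vertices, we define a formula $P_b(w,I)$ stating that $w$ has parity $b$ on $I$. For a singleton it is $\top$ or $\bot$. If $I$ has halves $I',I''$, then

$$P_b(w,I)=\bigvee_{c\in\mathbb F_2}P_c(w,I')\wedge P_{b+c}(w,I'').$$

Also define

$$S_d(w,w',I)=\bigvee_{b\in\mathbb F_2}P_b(w,I)\wedge P_{b+d}(w',I),\qquad K(w,I)=P_0(w,I)\wedge P_1(w,I).$$

We will use three implications:

$$S_d(w,w',I')\wedge S_{d'}(w,w',I'')\Rightarrow S_{d+d'}(w,w',I), \tag{7}$$

$$S_d(w,w',I)\wedge S_{d'}(w',w'',I)\Rightarrow S_{d+d'}(w,w'',I)\vee K(w',I), \tag{8}$$

$$K(w,I)\Rightarrow K(w,I')\vee K(w,I''). \tag{9}$$

Each is a valid monotone implication of bounded size, with the formulas $P_b$ on the smallest intervals involved treated as independent variables. For (7), add the parities in the two true disjuncts. For (8), the two true disjuncts either assign the same parity to $w'$ or assign both parities to it. For (9), two decompositions with different sums must differ on one half.

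Repeated use of (9) turns $K(w,I)$ into a balanced disjunction of conjunctions of $\top$ and $\bot$. Hence $K(w,I)\Rightarrow\bot$ in $O(n)$ rounds.

The derivation of $\bot$ from $\top$ is now as follows.

1. Duplicate $\top$ into a balanced conjunction indexed by $(t,v)$, with $t<2L$ and $v<L$.
2. Replace leaf $(t,v)$ by $S_{e_t(v)}(w_t,w_{t+1},\{v\})$. When (6) holds, one disjunct is $\top\wedge\top$, so this is a lattice rule. Otherwise declare the leaf's window bad.
3. Apply (7) for $n$ rounds. On the full vertex set $I$, this gives $S_{d_t}(w_t,w_{t+1},I)$ for each $t$, where $d_t=1$ exactly when $t=L$.
4. Merge adjacent time intervals by (8) for $n+1$ rounds. After each round, reduce the new disjuncts $K$ to $\bot$ and remove them.
5. Since $w_0=w_{2L}=0$, what remains is $S_1(0,0,I)\Rightarrow K(0,I)\Rightarrow\bot$.

There are $O(n^2)$ rounds. Each rewrites subformulas at one depth, using one of a fixed number of rules. The rule is computable in polynomial time from the address of the subformula. In particular, every subscript $d$ is determined by a single $e_t$, or by whether a time interval contains $L$. The whole derivation therefore consists of polynomially many parallel moves.

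### 3.5 Proof of Theorem 1

Start with the constant expression $0$, whose point lies on the line $y=0$. Apply Proposition 2 to the moves of Section 3.4 in order. Convert the resulting expression to a game by Proposition 1, choosing $\delta$ last.

A solution of (1) gives points $z_0,\dots,z_m$ at the successive stages of the derivation. Extend all drawings by $W$ outside $[-1,1]^2$. Then $z_0$ is within $\delta$ of $\top$, and $z_m$ lies on the line $x=0$.

Rescaling the windows turns the constants of Proposition 3 into numbers bounded by $2^{\operatorname{poly}}$, independently of the precision $k$. Choose $k$ polynomially large, so that all accumulated errors are smaller than $1/100$ of the smallest window side. The moves take place in $[-1,1]^2$, so the hypothesis $|y|\le2$ of Proposition 2 holds inductively.

Suppose that no point lies within the accumulated error of a bad window of its stage. By induction, every point is then close to the drawing of its stage. In particular $z_m$ is close to $\bot$, which is impossible.

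Thus some point is close to a bad window. We find that window by testing the boundedly many windows near each point, and read off an End-of-Line solution. This proves hardness, and membership in PPAD was recalled in Section 1. ∎

## 4 Discussion

Theorem 1 places the boundary for two-action games on trees between degree two and degree three. Our reduction uses exponentially small $\varepsilon$, and the known approximation algorithms explain why inverse-polynomial accuracy would not suffice. Our payoffs also contain products of two neighbors' probabilities. The narrower class of two-action *polymatrix* games on trees is therefore not covered.

Several ingredients have precedents. Appendix C uses the classical commutator method for approximating flows, which Berger and Turaev (2022) applied to horizontal and vertical shears. Proving lattice inequalities by duplicating parts of graphs goes back to Haiman (1985). Implication (5) is the switch rule of deep inference (see Brünnler, 2003), and Section 3.4 is in the tradition of monotone counting proofs (Atserias, Galesi and Gavaldà, 2001). The main new step is Proposition 5, which obtains the switch rule in the plane from a Brouwer instance.

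## Appendix A: Proof of Proposition 1

A player with probability $x$ represents the value $M(2x-1)$, for a scale $M$ specific to that player. Each subexpression has an output player $o$. This is its only player adjacent to the external player holding its input. At the root, the input is the constant $0$. We identify players with their values.

For $\operatorname{sgn}$, the player $o$ has scale $1$, and its gain is the input.

For either construction in (2), introduce an additional player $v$ adjacent to $o$. Give them the gains

$$g_o=\alpha-v,\qquad g_v=o-\beta.$$

Let $o_1,o_2$ be the children's output players, and let $u$ be the input.

- For combination, attach both children to $v$, and put $\alpha=u$ and $\beta=f(o_1,o_2)$.
- For feedback, attach $E_1$ to $v$ and $E_2$ to $o$, and put $\alpha=f(u,o_2)$ and $\beta=o_1$.

The graph is a tree of maximum degree three, and each gain is multilinear in the neighbors.

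Choose the output scales from the leaves upward, with $M_o\ge\max|\beta|+1$. Then choose the other scales from the root downward, with $M_v\ge\max|\alpha|+1$. Products combine bounds from disjoint subtrees, so all scales have polynomial bit length.

Consider a solution of (1) with tolerance $\delta$. If $g_o>\delta$, then $o=M_o$. This gives $g_v\ge1$, hence $v=M_v$ and $g_o<0$, a contradiction. If $g_v>\delta$, then $v=M_v$. This gives $g_o\le-1$, hence $o=-M_o$ and $g_v<0$, again a contradiction. The negative cases are symmetric.

Thus $|v-\alpha|\le\delta$ and $|o-\beta|\le\delta$, which is a $\delta$-evaluation. Rescaling the payoffs into $[0,1]$ determines $\varepsilon$. ∎

## Appendix B: Proof of Proposition 2

We suppress $\delta$ in the formulas. The case distinctions below have slack at least $2^{-\operatorname{poly}}$, and all values and Lipschitz constants are at most $2^{\operatorname{poly}}$. A final choice of $\delta=2^{-\operatorname{poly}}$ therefore makes its contribution negligible.

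### B.1 Functions of one variable

Let $f$ be $\Lambda$-Lipschitz and constant on each side of $[-1,1]$, with $f(\pm1)$ rational. Define

$$f^{(2)}(u)=\begin{cases}f(u+1)-f(1),&u\le0,\\ f(u-1)-f(-1),&u\ge0.\end{cases}$$

Suppose that $E$ approximates $f$ within $\eta$, and that $|E|\le M$ with $M\ge1$. We approximate $f^{(2)}$ using $E$ only once. For a small $\gamma>0$, set

$$c=E(v)+4M\operatorname{zig}(v),\qquad v=\begin{cases}u+1,&c<-2M,\\ u/\gamma,&|c|<2M,\\ u-1,&c>2M.\end{cases}$$

At $c=\pm2M$, the value $v$ lies between the two adjacent choices. To build this, rescale the input and use two feedback nodes controlled by $\operatorname{sgn}(c\pm2M)$.

Let $u\ge2\gamma$. If $c<2M$, then $v>1$, so $\operatorname{zig}(v)=1$ and $c\ge3M$, a contradiction. Hence $c\ge2M$, which gives $\operatorname{zig}(v)\ge1/4$ and $v>-1$. It follows that $\operatorname{zig}(v)=1$, $c\ge3M$ and $v=u-1$. Symmetrically, $u\le-2\gamma$ gives $c=E(u+1)-4M$.

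Use $\operatorname{sgn}(u)$ to subtract the appropriate constant on each side. Then multiply by the indicator of $|u|>3\gamma$, formed from two more signs. The result approximates $f^{(2)}$ within $\eta+3\gamma\Lambda$.

This yields polynomial-size approximations, with exponentially small error, to three classes of functions.

1. *The ramp* $\rho(u)=\max(-1,\min(1,u))$. It satisfies $\rho(u)=\rho^{(2)}(2u)/2$. Starting from the constant $0$, each round halves the error, up to $O(\gamma)$. Rescaling gives the identity on exponentially long intervals.

2. *Fixed continuous, compactly supported functions that are algebraic over $\mathbb Q$ and analytic on each of finitely many closed rational intervals.* Subdivide the intervals so that Taylor series converge geometrically, and evaluate the truncations using combinations of ramps. Join the pieces by $f_0+\frac12(1+\operatorname{sgn}(u-t))(f_1-f_0)$. At $u=t$ both pieces approximate the same value, so the ambiguous sign is harmless.

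3. *Sums $\sum_{0\le j<2^m}b(j)\varphi(u-j)$*, where $\varphi$ is in class 2 and supported in $(0,1)$, and $b$ is an arithmetic formula in the bits of $j$. Repeated doubling periodizes $\varphi$. It also produces trapezoidal waves equal to the bits of $j$ on the support of $\varphi(u-j)$. Combine these according to the formula.

### B.2 The map $G$

Write $g(x)=x-h(x)$. For a small $\sigma>0$, perform five operations of type (3) in order:

$$y\leftarrow g'(x)y,\quad x\leftarrow x+\sigma y,\quad y\leftarrow y+\frac{h(x)}\sigma,\quad x\leftarrow x-\sigma y,\quad y\leftarrow y-\frac{h(g^{-1}(x))}\sigma.$$

In terms of the initial point, put $x_1=x+\sigma g'(x)y$. The final coordinates are

$$x_2=g(x_1)-\sigma g'(x)y=g(x)+O(\sigma|y|),\qquad \frac{x_1-g^{-1}(x_2)}\sigma=y+O(\sigma y^2).$$

This implements $G$ with exponentially small error, for all $x$ and exponentially bounded $y$. Exchanging $g$ and $g^{-1}$ implements $G^{-1}$. By class 3, the construction also applies $G$ in any set of unit columns selected by a formula.

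### B.3 Selecting cells

Rescale so that the cells are unit squares indexed by $0\le i,j<2^m$. The local move lies in an inner square of its cell. Shears built from class 3 can translate all inner squares in a row or column by an integer given by a formula.

Two such shears send the inner square of cell $(i,j)$ first to $(i+2^mj,j)$ and then to $(i+2^mj,0)$. Next, process the gates of the selecting circuit. For each gate, shift vertically by its value, shift row $1$ horizontally by a fresh power of two, and shift back down according to the new bit of the column index.

The composition $\Psi$ is a homeomorphism, and both $\Psi$ and $\Psi^{-1}$ are $2^{\operatorname{poly}}$-Lipschitz. It sends the selected inner squares exactly to those in row $0$ whose column index is a correct accepting transcript. A formula recognizes these indices. After conjugating by $\Psi$, it is enough to work in these cells.

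For an elementary map, apply $A$ along row $0$, and apply $B$ or $G$ in the selected columns. Their commutator is the required map.

For a fold, use the coordinates of $R$ in each selected column. Choose $g(x)=x/2$ for $|x|\le5$ and $g(x)=x$ for $|x|\ge9$. Apply $G^\kappa$, then add $2^{-\kappa}\theta$ to $x$, with $\theta$ as in (4), and then apply $G^{-\kappa}$. This equals (4) for $|x|\le2$. Outside the selected rectangles it moves points by $O(2^{-\kappa})$, which remains negligible after conjugation for polynomially large $\kappa$. Replacing $\theta$ by $-\theta$ gives the inverse relation.

Finally, compute the individual functions accurately enough to absorb the Lipschitz constants of these polynomially many operations. ∎

## Appendix C: Proof of Proposition 3

Enlarging needs no move. We treat redrawing in C.1 and C.2, and copying in C.3.

### C.1 Approximating isotopies

Let $U$ be an open part of a window. Consider the smooth compactly supported vector fields on $U$ whose flows are uniform limits of products of elementary maps with small rectangles in $U$. By the product and commutator formulas for flows, they form a Lie algebra $\mathfrak L$. By Gronwall's inequality, $\mathfrak L$ contains every smooth compactly supported field that is a uniform limit of its members.

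Let $a,b$ be smooth functions supported on the two sides of a small rectangle in $U$. Approximating them by rational splines and using the commutator formula shows that $\mathfrak L$ contains

$$a(y)b'(x)\,\partial_x,\qquad a(y)b'(x)\,\partial_y-a'(y)b(x)\,\partial_x.$$

The first family gives every product $a(y)c(x)\partial_x$ with $\int c=0$. The bracket of two of its members is $a_1a_2(b_1'b_2''-b_2'b_1'')\partial_x$. For $b_1=b_2'$, the factor in $x$ has nonzero integral. Thus the restriction on $\int c$ disappears, and $\mathfrak L$ contains all horizontal fields.

The second family now gives $a(y)b'(x)\partial_y$. Its bracket with $\tilde a(y)c(x)\partial_x$ has vertical part $\pm a\tilde a\,c\,b''\partial_y$. Taking $\tilde a=1$ on the support of $a$, and $b''=1$ on the support of $c$, gives all vertical fields.

By partitions of unity and subdivision of time, the end map of every compactly supported isotopy of $U$ is a uniform limit of products of elementary maps.

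### C.2 Redrawing

There is an isotopy $h_t$, supported in the window and affine near each box, such that $h_1(D)\subseteq D'$. To obtain it, shrink the boxes, carry them along the isotopy of the graph, and enlarge them again. We may keep them small and separated throughout.

We first make the approximation exact near the boxes. A rational affine map close to the identity is a product of horizontal and vertical affine shears and a horizontal scaling, all close to the identity. Near a given box, each factor agrees with some $A$, $B$ or $G$ that is $C^1$-close to the identity. Take its commutator with a fixed shear that moves the box out of its supporting strip. This elementary map equals the factor near the box, avoids the other boxes, and is $C^1$-close to the identity.

Subdivide $h_t$ into small increments, perturbing it so that their affine parts are rational. Correct each increment near the boxes by the maps just constructed. The remainder is the identity near the boxes and is $C^1$-close to the identity, so C.1 applies to it on their complement.

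We can therefore approximate $h_1$ uniformly while matching it on a closed set $K_0$, consisting of small neighborhoods of the boxes and a collar of the window's boundary.

It remains to create room for the approximation error. Near a smooth boundary point of the solid, we can push the solid strictly into itself. After conjugating by a locally affine map as above, assume that the boundary is not horizontal and the solid lies to its right. Use the elementary map

$$x\mapsto g\big(g^{-1}(x)+a(y)\big)-a(y),$$

where $a\ge0$ is a small bump, and $(g^{-1})'<1$ near the part of the boundary crossing its supporting strip. This map is increasing on horizontal lines and moves the boundary to the right.

Apply such pushes at the finitely many points where the boundary of the solid crosses $\partial K_0$, and call their product $e_0$. Precede $h_t$ by an inward isotopy along the remaining boundary arcs, supported off $K_0$. Then $h_1$ maps the compact part of $e_0(D)$ outside $\operatorname{int}K_0$ into the interior of the solid of $D'$. A sufficiently close approximation $e$ does the same, and equals $h_1$ on $K_0$.

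Hence $ee_0(D)\subseteq D'$, whatever the labels contain. All factors are bi-Lipschitz. This gives the error bound, and their inverses perform the dual step.

### C.3 Copying

Redraw so that the contents of the chosen disk lie in $[-1,1]\times[-\frac12,\frac12]$. Let the solid strands crossing its upper and lower arcs run straight up and down, and leave the rest of a neighborhood of $R$ empty.

The fold (4) produces three copies, translated by $-3$, $0$ and $3$. Only the right copy continues upward, and only the left copy continues downward. The upper strands of the left and middle copies are joined along $[-4,1]\times\{1\}$. The lower strands of the middle and right copies are joined along $[-1,4]\times\{-1\}$.

Let $D'$ be this image together with thin neighborhoods of the two segments. Straightening it gives exactly the graph specified by the copying step.

Near $D$, every image point either lies on a bi-Lipschitz branch that extends over a neighborhood of fixed size, or lies well inside one of the two thickened segments. Thus points near $D$ go to points near $D'$. For the same reason, a point at distance at least $C\eta$ from $D^c$ goes only to points at distance greater than $\eta$ from $(D')^c$. The contrapositive is the required bound for the inverse relation, which performs the dual step. ∎

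## Appendix D: Proof of Proposition 4

We first work with horizontally periodic drawings. Their left and right ends are treated in D.4.

### D.1 The honeycomb

A *diamond* $(p,r;\ell,m)$ has five edges. The edge $pr$ has label $Z$, the edges $p\ell,pm$ have label $Y$, and the edges $r\ell,rm$ have label $X$. Different diamonds may share vertices, but have separate edges.

The graph $\Gamma_k$ has a *site* at each $(i,j)$ with $i+j$ even and $0\le j\le2^k$. Site $s$ carries a diamond

$$D_s=(p_s,r_s;\ell_s,m_s),$$

whose vertices lie at its top, bottom, left and right, respectively.

Diagonally adjacent sites are joined by another diamond, called a *link*. A link uses the vertex $p$ of the lower site, $r$ of the upper site, $m$ of the left site, and $\ell$ of the right site. The vertices $p_s$ on the top level are identified with the top terminal. The vertices $r_s$ on the bottom level are identified with the bottom terminal.

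Fix a periodic drawing in which the boxes lie within $1/10$ of their sites, or of the centers of their links. Outside the disks of radius $1/5$ about the sites, the grid segments lie in the solid. Scale this drawing vertically so that its levels span $[-N,N]$.

The graph of $H$ is an edge $Z$ parallel to a path $Y,X$. In $\log(2N)$ rounds of duplication, produce a chain with one copy of $H$ in each period of width $2$, over $|x|\le2N$. Further duplication and reordering give four diamonds per period. They all share the terminals $p,r$, and consecutive ones share a side vertex. Splitting $p_s$ from the top terminal for each lower site, and $r_s$ from the bottom terminal for each upper site, gives $\Gamma_0$.

### D.2 Doubling the rows

Consider the row between two consecutive levels. From left to right its diamonds are

$$\dots,\ D_a,\ E_1,\ D_b,\ E_2,\ D_{a'},\ \dots,$$

where $a,a'$ are upper sites, $b$ is a lower site, and $E_1,E_2$ are links. Primes refer to the next period.

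By duplication, replace $E_1$ by three consecutive diamonds $E^-,D_c,E^+$, all sharing $p_b$ and $r_a$. The middle one will be a new site $c$.

Apply copying, with poles $m_c$ and $\ell_{c'}$, to the disk containing

$$E^+,\quad D_b,\quad E_2,\quad D_{a'},\quad (E^-)'.$$

Its upper arc passes through $p_b,\ell_{a'},p_{a'},m_{a'},p_{b'}$, and its lower arc passes through $r_a,\ell_b,r_b,m_b,r_{a'}$. Delete the middle copy. We mark new vertices with a circle.

The top copy contains the path

$$m_c,\ r_a^\circ,\ \ell_b^\circ,\ r_b^\circ,\ m_b^\circ,\ r_{a'}^\circ,$$

all of whose edges have label $X$. From its first three diamonds, keep only this path and the edges $m_cp_b$, $p_b\ell_{a'}$, $p_br_{a'}^\circ$ and $r_{a'}^\circ\ell_{a'}$. Shorten the path using $X\vee X\Rightarrow X$. What remains is the diamond $(p_b,r_{a'}^\circ;m_c,\ell_{a'})$. The top copy now consists of a link from $c$ to $a'$, the site $a'$, and a link from $a'$ to $c'$.

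Treat the last three diamonds of the bottom copy symmetrically, using the path

$$p_b^\circ,\ \ell_{a'}^\circ,\ p_{a'}^\circ,\ m_{a'}^\circ,\ p_{b'}^\circ,\ \ell_{c'},$$

all of whose edges have label $Y$. The bottom copy becomes a link from $c$ to $b$, the site $b$, and a link from $b$ to $c'$.

One row has become two, and all attachments to neighboring rows are preserved. Use this construction or its mirror image so that the subdivided link is always to the left of the site on the odd level. Doing so in every row gives $\Gamma_{k+1}$, with the old site $(i,j)$ at $(i+(j\bmod2),\,2j)$.

To perform these steps in disjoint windows, use the strip $j-\frac13<y<j+\frac43$ for row $j$, in row units. Process the even rows first, and put everything outside the odd rows' windows into its final position. Then process the odd rows and complete the redrawing.

Modulo the horizontal period, each window is an annulus containing a bounded graph. Only finitely many types occur, including those at the top and bottom. Each doubling therefore takes $O(1)$ parallel steps. After $\log(2N)$ doublings, the sites are the even integer points with $|y|\le N$.

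### D.3 Choosing the colors

Let $q_s$ be $p_s$ or $r_s$, according to the color of $s$. Extend the coloring to $|x|>N$ in any way that respects the top and bottom conditions.

Suppose that $q_s=p_s$. Duplicate the edge $p_sr_s$, and split $r_s$ between the left and right halves of the site. Split $m_s$ to separate the upper right link from the right half of the site, and split $\ell_s$ in the same way. The four branches at the site now meet only at $p_s$. Each lower branch consists of its link and one triangular half of $D_s$. For $q_s=r_s$, exchange top and bottom.

These steps take place in the disk about $s$. Redraw there so that the four branches enter their respective unit squares, and the grid segments have the required pattern. One further redrawing removes any solid protruding above $y=N$ or below $y=-N$.

Each unit square now contains a graph with two terminals $q_a,q_b$, where $a$ is the upper site and $b$ the lower one. Up to a mirror image, its link is $(p_b,r_a;m_a,\ell_b)$. There are four cases.

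1. The terminals are $r_a,p_b$. The link contains $H$.
2. The terminals are $p_a,p_b$. The path $p_a,r_a,p_b$ has labels $Z,Z$, and the path $p_a,m_a,p_b$ has labels $Y,Y$. They reduce to $Y\wedge Z$.
3. The terminals are $r_a,r_b$. Symmetrically, we obtain $X\wedge Z$.
4. The terminals are $p_a,r_b$. The two paths of case 2, followed by the triangle $p_b,r_b,\ell_b$, give $(Y\wedge Z)\vee H\Rightarrow H$.

Only deletion and lattice laws are used. The results are the formulas stated in the proposition.

### D.4 The two ends

Apply the periodic moves only within $|x|\le2N$. They all take place in $|y|\le5N/3$. Each has bounded horizontal range, and there are $O(\log N)$ of them.

The periodic description therefore remains valid for $|x|\le2N-O(\log N)$. For sufficiently large $N$, every point affected beyond that range lies in $W$. After each move, enlarge the drawing to include that part of $W$.

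At the end, the remaining periodic solid lies in $|y|\le N$, so its part with $|x|>N$ also lies in $W$. A final enlargement gives the required grid drawing. ∎
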